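\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbf C}
\newcommand{\FF}{\mathbf F}
\newcommand{\bm}{\mathbf m}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\title{Resolutions of Ideals of Nineteen or More\\ Uniform Fat Points in $\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I$ be the ideal of $n>9$ general points of $\PP^2$. Harbourne, Holay and Fitchett determined the minimal free resolution of the symbolic power $I^{(m)}$ for infinitely many $m$, assuming that certain Hilbert functions are the expected ones. Here it is shown, in characteristic $0$ and with no such assumption, that $I^{(m)}$ has the conjectured Hilbert function and the conjectured resolution for every $m$ and every $n\ge19$. The Uniform Resolution Conjecture is thereby reduced to eight values of $n$, none of them a square.
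\end{abstract}

\section{Introduction}

The study of plane curves with a common multiplicity $m$ at $n$ general points goes back to Nagata \cite{N}. Let $I(m;n)$ be the ideal of such curves. Two things are expected when $n>9$. The Hilbert function of $I(m;n)$ should be found by counting conditions, and $I(m;n)$ should have as few generators as that Hilbert function permits. The second expectation, due to Harbourne \cite{Ha}, is the Uniform Resolution Conjecture of \cite{HHF}. Together they determine the graded Betti numbers.

The main theorem of \cite{HHF} gives the expected resolution for infinitely many $m$ when $n$ is not a square, and for all large $m$ when $n$ is a square. It assumes that the Hilbert function of $I(m;n)$, and usually that of a second ideal, is as expected. Without such assumptions the resolution is known for $m\le3$ \cite{GM,Id,GI}, for $n=16$ \cite{HHF}, for even squares $n$ with $m\ge(\sqrt n-2)/4$ (by \cite{HHF} together with \cite{E2}), and for further families of pairs $(m,n)$ found in \cite{HR}. Nagata's conjecture has recently been proved \cite{O} (see also \cite{T,It}), but it locates the initial degree of $I(m;n)$ only to within about $(\sqrt n-3)/2$.

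Our main result, Theorem \ref{main}, gives both the Hilbert function and the resolution for all $m$ and all $n\ge19$, in characteristic $0$. This is not the whole conjecture: we do not settle $10\le n\le15$, $n=17$ or $n=18$.

The proof has three steps. First we expand along a conic, which turns both questions into interpolation problems for polynomials with weights $(1,4)$. Restriction of the cotangent bundle to conics is a basic tool in \cite{Id,GI}, and the relation of that bundle to $\PP(1,1,4)$ is a case of \cite{Hac}. Next we collide the points in groups of four. This follows \'Evain \cite{E1} and uses the transversality lemma of Ciliberto and Miranda \cite{CM}. It replaces one exact problem by two problems in which there is room for error. Finally we put the collided points at nodes of an elliptic curve and bound the error. The degeneration of theta functions to a sheared triangle of monomials, and the slicing of that triangle, come from the proof of Nagata's conjecture \cite{O}, in the form given by Tevelev \cite{T}. We need a version that bounds the slices from both sides, that allows for the nodes, and that can be applied twice in succession.

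\section{Background}

The ground field is algebraically closed of characteristic $0$. Our assertions concern generic ranks of matrices of polynomials with integer coefficients, so we may take it to be $\CC$. Let $R$ be the homogeneous coordinate ring of $\PP^2$. We write $s_+=\max\{s,0\}$, and exponents in a list of multiplicities denote repetition. For $\bm=(m_1,\dots,m_n)$, let $I(\bm;n)$ be the ideal of forms having multiplicity at least $m_i$ at the $i$-th of $n$ general points, and put $\ell=\sum\binom{m_i+1}2$. We use the terminology of \cite{HHF}.

\begin{definition}
The ideal $I=I(\bm;n)$ is \emph{unhindered} if $\dim I_t=\bigl(\binom{t+2}2-\ell\bigr)_+$ for all $t\ge0$. It is \emph{rank minimal} if, in addition, $I_t\otimes R_1\to I_{t+1}$ has maximal rank for the least $t$ with $I_t\ne0$.
\end{definition}

\begin{theorem}\label{main}
Let $n\ge19$ and $m\ge1$. Then $I(m;n)$ is unhindered and rank minimal. Thus, if $t\ge0$ is least such that $g=\binom{t+2}2-n\binom{m+1}2$ is positive, the minimal free resolution is
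\[
0\to R[-t-2]^{t+1-g}\oplus R[-t-1]^{(2g-t-2)_+}\to R[-t-1]^{(t+2-2g)_+}\oplus R[-t]^{g}\to I(m;n)\to0 .
\]
\end{theorem}

\begin{proof}
For $m\le3$ and $n>9$ the ideal is rank minimal by \cite{GM,Id,GI}. For $m\ge4$ apply Theorem \ref{tri} and Lemma \ref{conic} below. The resolution of a rank minimal ideal is formula $(*)$ in Section 2 of \cite{HHF}.
\end{proof}

Let $V$ be a finite dimensional space of meromorphic functions, possibly vector valued, on a connected complex surface. Consider the subspace vanishing to order $m_i$ at $p_i$ for each $i$, where the $p_i$ are distinct points at which $V$ is regular. Let $h(V;\bm)$ be its least possible dimension. The minimum is attained off a proper analytic set, so it can be computed in any coordinate chart.

We write $V_\nu\to V'$ if bases of the $V_\nu$ converge to a basis of $V'$, uniformly on some open set. Then $h(V_\nu;\bm)\le h(V';\bm)$ for large $\nu$. For example, given local coordinates $(z,y)$, the terms of lowest order in $y$ of the elements of $V$ span the \emph{initial space} $\bigoplus V_jy^j$. It is the limit of $V$ under $y\mapsto\epsilon y$. So passing to it preserves the dimension and does not decrease $h$.

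We also use the nonvanishing of Wronskians. A general point of multiplicity $s$ imposes $\min\{s,\dim U\}$ conditions on a space $U$ of functions of one variable. By placing $n'$ general points on $y=0$ we obtain
\begin{equation}\label{rows}
h\Bigl(\bigoplus V_ky^k;\,m^{n'}\Bigr)\le\sum_k\bigl(\dim V_k-n'(m-k)_+\bigr)_+ .
\end{equation}

\begin{definition}
Let $S_c\subset\CC[x,y]$ be spanned by the $x^uy^v$ with $u+4v\le c$. For $c\ge0$ its dimension is $\fl{(c+3)^2/8}$. If $c\equiv1\pmod4$, let $S'_c$ be spanned by the same monomials with $xy^{(c-1)/4}$ omitted. We call the spaces $S_c$ and $S'_c$ \emph{triangles}. They form a chain under inclusion. A triangle $S$ has \emph{maximal rank} for $\bm$ if $h(S;\bm)=(\dim S-\ell)_+$.
\end{definition}

\begin{theorem}\label{tri}
If $n\ge19$ and $m\ge4$, every triangle has maximal rank for $m^n$.
\end{theorem}

\begin{proof}
Use induction on $n$. The case $n\ge24m+12$ is Proposition \ref{large}, and the case $n\le24m+11$ is Proposition \ref{small}.
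\end{proof}

\begin{lemma}\label{conic}
If every triangle has maximal rank for $\bm$, then $I=I(\bm;n)$ is rank minimal.
\end{lemma}

\begin{proof}
Let $u,v$ be affine coordinates on $\PP^2$, and put $x=u$ and $y=v-u^2$. If $y^jf$ has degree at most $t$ in $u,v$, then $f|_{y=0}$ has degree at most $2t-4j$ in $x$. So the polynomials of degree at most $t$ have initial space contained in $S_{2t}$. As $\dim S_{2t}=\binom{t+2}2$, the ideal is unhindered.

Let $\Omega_t$ be the space of pairs $(f,g)$ such that $f$, $g$ and $uf+vg$ have degree at most $t$. The kernel of $I_t\otimes R_1\to I_{t+1}$ has dimension $h(\Omega_t;\bm)$. Replace $(f,g)$ by $(f+ug,g)$, which does not change orders of vanishing. On $y=0$ we have $uf+vg=x(f+xg)$, so there $f+xg$, and hence also $g$, has degree at most $2t-1$. An element of $\Omega_t$ divisible by $y^j$ lies in $y^j\Omega_{t-2j}$. The initial space is therefore contained in $S_{2t-1}\oplus S_{2t-1}$.

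If $t$ is even, then $2\dim S_{2t-1}=t(t+2)$, and we get
\begin{equation}\label{ker}
h(\Omega_t;\bm)\le(t(t+2)-2\ell)_+ .
\end{equation}
If $t$ is odd, the coefficient of $y^{(t-1)/2}$ in the initial space comes from $\Omega_1$, and is spanned by $(1,0)$, $(x,1)$ and $(0,x)$. An element of the initial space with second entry $0$ thus has first entry in $S'_{2t-1}$. Hence $h(\Omega_t;\bm)\le h(S_{2t-1};\bm)+h(S'_{2t-1};\bm)$. The dimensions of these two triangles differ by $1$ and have sum $t(t+2)$, so \eqref{ker} holds again.

When $I_t\ne0$ we have $3\dim I_t-\dim I_{t+1}=t(t+2)-2\ell$. So \eqref{ker} says that the multiplication map has maximal rank.
\end{proof}

\begin{lemma}\label{collide}
Let $S$ be a triangle and let $4r\le n$. Put
\[
h^+(S)=h(S;(2m)^r,m^{n-4r}),\qquad h^-(S)=h(S;(2m+1)^r,m^{n-4r}).
\]
Then $h(S;m^n)\le\max\{h^-(S),\,h^+(S)-rm\}$.
\end{lemma}

\begin{proof}
We first show, for any list $\bm$, that
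\begin{equation}\label{four}
h(S;m^4,\bm)\le\max\{h(S;2m+1,\bm),\ h(S;2m,\bm)-m\}.
\end{equation}
Impose $\bm$ at general points, and take a further general point as origin. The elements of order at least $2m$ there have degree $2m$ parts forming a space $W$ of binary forms, with $\dim W=h(S;2m,\bm)-h(S;2m+1,\bm)$. For general linear coordinates $u,v$, the forms in $W$ divisible by $u^m$ make up a space of dimension $(\dim W-m)_+$, by the Wronskian.

Let $Q_1=uv$ and $Q_2=u^2+\epsilon v^2$. As $\epsilon\to0$, the span of the $Q_1^jQ_2^{m-j}$ tends to the space of all forms of degree $2m$ divisible by $u^m$. So for small $\epsilon\ne0$, the elements of our system lying in $(Q_1,Q_2)^m$ form a space of dimension at most $h(S;2m+1,\bm)+(\dim W-m)_+$. Since $\CC[u,v]$ is finite and free over $\CC[Q_1,Q_2]$, this ideal is the flat limit of $(Q_1-s,Q_2-s)^m$. For $s\ne0$ the latter defines four points of multiplicity $m$. This proves \eqref{four}.

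Applying \eqref{four} $r$ times gives $h(S;m^n)\le\max_{0\le s\le r}(\varphi(s)-sm)$, where
\[
\varphi(s)=h(S;(2m)^s,(2m+1)^{r-s},m^{n-4r}).
\]
A space of the kind counted by $\varphi(s+2)$ contains two of the kind counted by $\varphi(s+1)$, and these meet in one counted by $\varphi(s)$. So $\varphi$ is convex, and the maximum occurs at $s=0$ or $s=r$.
\end{proof}

The schemes occurring in $h^+$ and $h^-$ have lengths $\ell-rm$ and $\ell+r(m+1)$, where from now on $\ell=n\binom{m+1}2$.

\section{When $n$ is large compared with $m$}

\begin{proposition}\label{large}
Let $m\ge4$ and $n\ge24m+12$. If Theorem \ref{tri} holds for fewer than $n$ points, then every triangle $S$ has maximal rank for $m^n$.
\end{proposition}

\begin{proof}
Put $r=\fl{n/4}\ge6m+3$ and $\chi=\dim S-\ell$. The hypothesis applies to $r$ points and to $r+3$ points. The scheme $(2m+1)^r$ has length at least $\ell$, since $2r\ge3m$. Hence $h^-(S)\le\chi_+$.

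The scheme defining $h^+$ is contained in $(2m)^{r+3}$, which has length at most $\ell$ since $r\ge6m+3$. The cokernel of restriction from $S$ to the larger scheme, and hence to the smaller one, has dimension at most $(-\chi)_+$. Thus $h^+(S)\le\chi+rm+(-\chi)_+=\chi_++rm$. Now apply Lemma \ref{collide}.
\end{proof}

\section{Graded spaces on curves}

Fix $m\ge1$, $r\ge1$ and $M\in\{2m,2m+1\}$, and put $\beta=2r(M-2m+1)\le4r$. Let $X$ be $\PP^1$ or an elliptic curve, with canonical divisor $K=-[0]-[\infty]$ or $K=0$ respectively. Let $B$ be an effective integral divisor of degree $2r$ on $X$. Spaces $H^0(\cdot)$ on $X$ are regarded as spaces of rational functions.

\begin{definition}
Let $D,D^*,N$ be real divisors on $X$ with $A=\deg N>0$. Put
\[
D_j=D-jN-(M-2j)_+B,\qquad D^*_j=D^*-jN-(M-2j-1)_+B .
\]
A space $V=\bigoplus_{j\ge0}V_jy^j\subset\CC(X)[y]$ is \emph{bounded above} by $(D,N)$ if $V_j\subset H^0(\fl{D_j})$ for all $j$. It is \emph{bounded below} by $(D^*,N)$ if $H^0(K+\ce{D_j^*})\subset V_j$ whenever $\deg D_j^*>0$. We set
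\[
d=\deg D/\sqrt A,\qquad d^*=(\deg D^*+A)/\sqrt A .
\]
\end{definition}

The condition $\deg D^*_{m-1}>0$ can be written as
\[
\mathrm H(A):\qquad d^*\sqrt A-mA>\beta .
\]
For fixed $d^*$ and $4r\le A\le A'$, condition $\mathrm H(A')$ implies $\mathrm H(A)$, because $m\sqrt A+\beta/\sqrt A$ increases with $A$ in this range. The next lemma increases $A$ without changing $d$ or $d^*$.

\begin{lemma}\label{shear}
Let $V$ be bounded above by $(D,N)$. Let $Q$ be a point outside $B$, and let $\alpha>0$. Suppose that for some rational function $\sigma$ the divisor $\operatorname{div}\sigma+N-2B+\alpha Q$ is effective and does not contain $Q$. Put $\gamma=A+\alpha$ and
\[
N'=N+\alpha\Bigl(1+\frac\gamma A\Bigr)Q,\quad D'=D+\frac{\alpha\deg D}A\,Q,\quad D'^*=D^*+\frac{\alpha(\deg D^*-\gamma)}A\,Q .
\]
Then $A'=\deg N'=\gamma^2/A$, and the new divisors have the same $d$ and $d^*$. The initial space $V'$ of $V$ with respect to $y-\sigma$ is bounded above by $(D',N')$. If $V$ is bounded below by $(D^*,N)$ and $\mathrm H(A')$ holds, then $V'$ is bounded below by $(D'^*,N')$.
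\end{lemma}

\begin{proof}
The assertions about degrees are direct computations. Substituting $\sigma y$ for $y$ replaces $N$ by $N+\operatorname{div}\sigma$, so we may assume $\sigma=1$. Then $\gamma\ge4r$. Away from $Q$, the divisors $D_j$ and $D_j^*$ are nonincreasing in $j$. At $Q$, their coefficients increase by $\alpha$ at each step.

For the upper bound, let $g=\sum g_jy^j\in V$ be nonzero, divisible by $(y-1)^k$, and of degree $J+k$ in $y$. The coefficient of $(y-1)^k$ in $g$ is $\sum_{j\ge k}\binom jkg_j$. It satisfies the bound given by $D_k$ away from $Q$. Let $s$ be the coefficient of $Q$ in $D$, and expand $g$ in a local parameter $z$ at $Q$. If $p>s+J\alpha$, the coefficient of $z^{-p}$ is divisible by $y^{J+1}(y-1)^k$, so it is zero. Thus every $g_j$ has pole order at most $s+J\alpha$ at $Q$. In particular $0\ne g_{J+k}\in H^0(\fl{D_{J+k}-k\alpha Q})$, which forces $J\le(\deg D-k\gamma)/A$. So $s+J\alpha$ is at most the coefficient of $Q$ in $D'_k$, as required.

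For the lower bound, fix $k$ with $\deg D'^*_k>0$ and put $G_j=D^*_{j+k}-k\alpha Q$. We have $G_j\le D_i^*$ for $j\le i\le j+k$. If $\deg G_j>0$, it follows that $fy^j(y-1)^k\in V$ for every $f\in H^0(K+\ce{G_j})$. Hence
\begin{equation}\label{Gj}
H^0(K+\ce{G_j})\subset V'_k\qquad\text{if }\deg G_j>0 .
\end{equation}

Put $u=\deg D^*-(m-1)\gamma$. Condition $\mathrm H(A')$ reads $(\gamma/A)(u-\alpha)>\beta$, and since $\beta\le\gamma$ it gives $u>\beta$. For $i=j+k\le m-1$ we then have
\[
\deg G_j-j\alpha=\deg D^*-i\gamma-2r(M-2i-1)\ge u-\beta>0 .
\]
In particular $\deg G_0>0$ if $k<m$. If $k\ge m$, the same follows from $\deg D'^*_k=(\gamma/A)(\deg G_0-\alpha)$.

Let $J\ge0$ be least with $\deg G_{J+1}\le\alpha$. The last display shows that $J+1+k\ge m$, and therefore
\begin{equation}\label{J}
J\ge(\deg D^*-(k+1)\gamma)/A .
\end{equation}
For $1\le j\le J$, the divisors $G_0+(j-1)\alpha Q$ and $G_j$ have maximum $G_0+j\alpha Q$ and minimum $G_j-\alpha Q$. The minimum has positive degree, so $H^1(K+\ce{G_j-\alpha Q})=0$. This gives
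\[
H^0(K+\ce{G_0+j\alpha Q})=H^0(K+\ce{G_0+(j-1)\alpha Q})+H^0(K+\ce{G_j}).
\]
By \eqref{Gj} and induction, $V'_k\supset H^0(K+\ce{G_0+J\alpha Q})$. By \eqref{J}, $G_0+J\alpha Q\ge D'^*_k$.
\end{proof}

To use an irrational $\alpha$ we need a divisor $N$ with an irrational coefficient. As in \cite{O,T}, this comes from the curves $E_q=\CC^*/q^{\mathbf Z}$, where $q$ runs through a sequence of positive numbers tending to $0$. We pass to subsequences freely.

A sequence of points of $E_q$ can then be represented by numbers $z_q\in\CC^*$ of one of two kinds. Either $z_q\to z\in\CC^*$, in which case we call the point \emph{convergent} and give it the limit $[z]$. Or else $z_q\to0$, $q/z_q\to0$ and $\log|z_q|/\log q\to\tau\in[0,1]$, in which case we give it the limit $(1-\tau)[0]+\tau[\infty]$. By linearity, a sequence of divisors $Z$ on $E_q$ with fixed coefficients has a limit $\bar Z$. This is a real divisor on $\PP^1$ of the same degree, and it is effective if $Z$ is.

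\begin{lemma}\label{tate}
If $Z$ is integral, then along a subsequence $H^0(E_q,Z)$ tends to a space between $H^0(K_{\PP^1}+\ce{\bar Z})$ and $H^0(\fl{\bar Z})$. Consequently, if the points of $B$ are convergent, spaces on $E_q$ bounded above by $(D,N)$ have a limit on $\PP^1$ bounded above by $(\bar D,\bar N)$. If they are also bounded below by $(D^*,N)$, the limit is bounded below by $(\bar D^*,\bar N)$.
\end{lemma}

\begin{proof}
Let $\vartheta(z)=\prod_{l\ge0}(1-q^lz)\prod_{l\ge1}(1-q^l/z)$, so that $\vartheta(qz)=-\vartheta(z)/z$. Form a product $\Theta$ over the points of $Z$, with their multiplicities, using the factor $\vartheta(z/z_q)$ for a convergent point and $\vartheta(z_q/z)$ for any other. Then $\Theta$ tends to a rational function $\Theta_0$ with $\Theta_0(0)=1$, whose divisor agrees with $\bar Z$ on $\CC^*$.

Let $\delta=\deg Z$. We have $\Theta(qz)=\lambda z^{-\delta}\Theta(z)$, where $|\lambda|=q^{s_q}$ and $s_q\to s$, with $-s$ the coefficient of $[0]$ in $\bar Z$. Multiplication by $\Theta$ identifies $H^0(Z)$ with the space of convergent Laurent series $\sum g_lz^l$ satisfying $\lambda g_{l+\delta}=q^lg_l$.

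If $\delta<0$ this space is zero. If $\delta=0$ it is zero or spanned by $z^{s_q}$. If $\delta>0$ it has a basis indexed by the integers $l\in[s_q,s_q+\delta)$, the $l$-th element having $g_l=1$ and being supported on $l+\delta\mathbf Z$. By the recursion, this element tends to $z^l$ if $s<l<s+\delta$. Otherwise it tends, along a subsequence, to a nonzero combination of $z^s$ and $z^{s+\delta}$. The limits are independent, since their supports lie in distinct classes modulo $\delta$. Dividing by $\Theta_0$ gives the first assertion.

For the second, apply the first to $\fl{D_j}$ and $\ce{D_j^*}$, and use compactness of the Grassmannian to obtain a limit of $V_j$.
\end{proof}

Regard the $(x,y)$-plane as the complement, in the Hirzebruch surface $\FF_4$, of the negative section $\Sigma$ and a fiber $F$. Then $H^0(u\Sigma+cF)$ consists of the elements of $S_c$ of degree at most $u$ in $y$.

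\begin{lemma}\label{curves}
Let $a=4b+i$ with $b\ge2$ and $0\le i\le4$. Let $r\le(b-1)(a-2b-2)$, let $0<\tau<1$, and put $P_0=q^\tau\in E_q$. For a sequence $q\to0$ there are maps $\phi:E_q\to\FF_4$, birational onto curves $C\in|b\Sigma+aF|$, with the following properties.
\begin{itemize}
\item[(a)] The divisors $G=\phi^*F$ and $P=\phi^*\Sigma$ are reduced and disjoint. If $i>0$ then $P_0\in P$. All other points of $G+P$ are convergent.
\item[(b)] The curve $C$ has $r$ ordinary nodes in the affine plane such that the fibers through them pull back to convergent points.
\end{itemize}
\end{lemma}

\begin{proof}
Take for $G$ a set of $b$ points of $\CC^*$. By Lemma \ref{tate}, $H^0(E_q,G)$ tends to the space of functions in $H^0(\PP^1,G)$ having equal values at $0$ and $\infty$. A general such function $x_0$ has degree $b$ and is unramified at $0$ and $\infty$.

If $i>0$, let $P$ consist of $P_0$ and $i-1$ general points of $\CC^*$. Then $H^0(E_q,4G+P)$ tends to $\Lambda=H^0(\PP^1,4G+P-P_0)$. If $i=0$, let $P=0$. The limit $\Lambda$ is then the complete linear system of $4G$ on the nodal curve obtained by identifying $0$ with $\infty$. In both cases $\Lambda$ has degree at least $8$, so it separates subschemes of length at most $7$ of the curve in question.

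Take $y_0\in\Lambda$ general, and consider $(x_0,y_0):\PP^1\to\FF_4$. Two branches can meet only in a common fiber of $x_0$, and the differential can vanish only at a ramification point of $x_0$. In a given fiber, a meeting of branches or a vanishing differential is one condition on $y_0$. A tangency or a triple point in an unramified fiber is two conditions. Hence the map is birational and the image has only ordinary nodes. These avoid any prescribed finite set of fibers, apart from the node joining $0$ to $\infty$ when $i=0$.

A curve in $|b\Sigma+a'F|$ has arithmetic genus $(b-1)(a'-2b-1)$. Here $a'=a-1$ if $i>0$, and $a'=a$ if $i=0$. So at least $(b-1)(a-2b-2)$ nodes lie in the affine plane, over unramified fibers of $x_0$ contained in $\CC^*$.

Choose $x_q\in H^0(G)$ and $y_q\in H^0(4G+P)$ tending to $x_0$ and $y_0$. If $i>0$, perturb $y_q$ so that it has a pole at $P_0$. Put $\phi=(x_q,y_q)$. Transverse crossings persist for small $q$. Since $x_q$ and $x_0$ have the same degree, the fibers of $x_q$ through these crossings converge to those of $x_0$. So no third branch appears, and $\phi$ is birational.
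\end{proof}

For such a curve let $B$ be the preimage of the $r$ nodes, and let $\Gamma\ge B$ be the conductor of $E_q\to C$. Put
\[
H=G+\tfrac14P,\qquad N=aH,\qquad D=cH,\qquad D^*=cH-\Gamma-\tfrac{i+2}4P .
\]
Adjunction gives $\deg\Gamma=a^2/4-3a/2-i(i+2)/4$. Therefore
\begin{equation}\label{start}
A=a^2/4,\qquad d=c/2,\qquad d^*=c/2+3 .
\end{equation}

\begin{lemma}\label{columns}
Assume $A\ge4r$. Let $W\subset S_c$ consist of the polynomials of multiplicity at least $M$ at the $r$ nodes. Let $V$ be its initial space with respect to the equation $f$ of $C$, at a general point of $C$. Then $V$ is bounded above by $(D,N)$.

Suppose also that $\mathrm H(A)$ holds and, if $M=2m+1$, that $c+6>a(m+1)$. Then $V$ is bounded below by $(D^*,N)$, and $\dim W=\dim S_c-r\binom{M+1}2$.
\end{lemma}

\begin{proof}
Put $c_j=c-aj$. The space $V_j$ consists of the pullbacks to $E_q$ of the $g\in S_{c_j}$ of multiplicity at least $M-2j$ at the nodes. This gives the upper bound.

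Blow up the $r$ nodes. Let $\mathcal E$ be the exceptional divisor and $\tilde C$ the proper transform of $C$. Put
\begin{align*}
L_j&=\fl{(c_j+1)/4}\Sigma+c_jF-\max\{M-2j,-1\}\mathcal E,\\
L_j^\circ&=\fl{(c_j-i+1)/4}\Sigma+c_jF-\max\{M-2j,1\}\mathcal E\ \sim\ L_{j+1}+\tilde C .
\end{align*}
The conductor of $\tilde C$ is $\Gamma-B$. So $L^\circ_j|_{\tilde C}$ contains the direct image of $\mathcal O_{E_q}(\ce{D_j^*})$, with finite colength.

We claim that $H^1(L_j)=0$ for all $j\ge0$. If $2j\ge M$, the term in $\mathcal E$ does not affect cohomology. The claim then follows by pushing forward to $\PP^1$, after applying Serre duality if the coefficient of $\Sigma$ is at most $-2$.

If $2j<M$, use descending induction. The hypotheses give $\deg D_j^*>0$, so $H^1(L_j^\circ|_{\tilde C})=0$ and hence $H^1(L_j^\circ)=0$. Now $L_j$ is $L_j^\circ$ or $L_j^\circ+\Sigma$, and $L_j\cdot\Sigma\ge-1$. So $H^1(L_j)=0$.

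It follows that $H^0(L_j^\circ)\to H^0(L_j^\circ|_{\tilde C})$ is onto for all $j$, which gives the lower bound. The vanishing of $H^1(L_0)$ gives $\dim W$.
\end{proof}

\section{When $n$ is small compared with $m$}

In this section $m\ge4$ and $19\le n\le24m+11$. Put $\theta=\sqrt n$ and $\mu=m+\frac12$. We choose $a$, $b$ and $r$ as below, and set $i=a-4b$ and
\[
\kappa=2r-(n-3\theta)/2 .
\]
For $n\le42$ the choices are as follows.
\[
\begin{array}{c|ccccccc}
n&19&20&21\text{--}24&25\text{--}30&31\text{--}35&36\text{--}38&39\text{--}42\\\hline
a&8&8&9&10&11&12&12\\
b&2&2&2&2&2&2&3\\
r&2&2&3&4&5&6&8\\
\kappa>&1.03&0.708&1.34&1.21&1.37&2.24&4.72
\end{array}
\]
For $n\ge43$ take $a=\fl{2\theta}$ and $r=\fl{a^2/16}-1$, and choose $b$ so that $1\le i\le4$. Then $2r\ge(a^2-9)/8-2$, so $\kappa>\theta-3$.

In all cases $r\le(b-1)(a-2b-2)=((a-4)^2-i^2)/8$. For $a\ge15$ this follows from $a(a-8)/8\ge a^2/16-1$, and for smaller $a$ it is checked directly. Let $A_0=a^2/4$. Put $A_1=A_0$ if $i>0$, and $A_1=(A_0+1)^2/A_0$ if $i=0$. In all cases
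\[
4r+4\le A_0\le A_1\le n .
\]
We also have
\begin{equation}\label{room}
(\kappa-1)m\ge n/8\qquad\text{if }n\ge36 .
\end{equation}
For $n\le56$ this follows from $m\ge4$. For $n\ge57$ it follows from $\kappa>4.5$ and $n\le24m+11$.

Call $c$ \emph{critical} if $\dim S_{c-1}<\ell<\dim S_{c+1}$. Put
\[
\chi=\dim S_c-\ell,\qquad w=\theta(c+3)/2-n\mu .
\]
The formula for $\dim S_c$ gives
\begin{equation}\label{chi}
\chi=w\mu+\frac{w^2}{2n}+\frac n8-\eta,\qquad 0\le\eta\le\tfrac12 .
\end{equation}
For critical $c$ we have $(c+2)^2<4nm(m+1)<(c+4)^2$. Since $\mu-1/(8m)<\sqrt{m(m+1)}<\mu$ and $n/(8m)<\theta$, this gives
\begin{equation}\label{wrange}
-3\theta/2<w<\theta/2 .
\end{equation}

\begin{lemma}\label{levels}
Let $c$ be critical.
\begin{itemize}
\item[(a)] There are integers $e_0,\dots,e_m$ with $e_m\ge0$ such that $h^+(S_c)\le\sum(e_k)_+$ and
\[
\sum e_k=\chi+rm,\qquad e_k\le(w+2r-\kappa+1)_+,\qquad e_k\ge w+\kappa-1\quad(k<m).
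\]
\item[(b)] There are integers $e_0,\dots,e_m$ with $e_m\ge0$ such that $h^-(S_c)\le\sum(e_k)_+$ and $e_k\le(w-\kappa+1)_+$. If $n=20$ and $w>0$, then also
\[
\sum e_k=\chi-r(m+1),\qquad e_k\ge w+\kappa-2r-1\quad(k<m).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Take $M=2m$ for (a) and $M=2m+1$ for (b). Put $\alpha=\sqrt{A_1n}-A_1$. Let $\rho=a/4$ if $i>0$, and $\rho=2+1/A_0$ if $i=0$. Since $\rho>1$, we can choose $\tau\in(0,1)$ with $\rho\tau+\alpha\in\mathbf Z$. Take the curves of Lemma \ref{curves}, and put the $r$ points of multiplicity $M$ at the nodes. We specialize the resulting space $W$ in four steps.
\begin{enumerate}
\item Pass to the initial space of Lemma \ref{columns}.
\item If $i=0$, apply Lemma \ref{shear} on $E_q$, with $Q=P_0$ and with $1$ in place of $\alpha$. The function $\sigma$ exists because $N-2B+P_0$ is integral of degree at least $5$. In either case $N$ now has degree $A_1$ and coefficient $\rho$ at $P_0$, and its other points are convergent.
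\item Apply Lemma \ref{tate}. The coefficient of $\bar N$ at $\infty$ is $\rho\tau$.
\item If $\alpha>0$, apply Lemma \ref{shear} on $\PP^1$ with $Q=\infty$. The divisor $\bar N-2\bar B+\alpha[\infty]$ has degree at least $4$, is integral at $\infty$, and has at most four nonintegral coefficients. So its integral part has positive degree, and $\sigma$ exists.
\end{enumerate}
We obtain a space $\bigoplus V_ky^k$ on $\PP^1$, of dimension $\dim W$, which is bounded above with $A=n$ and $d=c/2$.

By \eqref{start}, $\mathrm H(n)$ reads $w+n/2+3\theta/2>\beta$. In case (a) this holds by \eqref{wrange}. In case (b) it holds if $n=20$ and $w>0$, and then also $c+3>2\theta\mu>8(m+1)$. In these cases $\mathrm H(A_0)$ and $\mathrm H(A_1)$ hold too. So the final space is bounded below with $d^*=c/2+3$, and $\dim W$ is given by Lemma \ref{columns}.

For $k>m$ we have $\deg D_k\le\theta c/2-n(m+1)<0$ by \eqref{wrange}, so $V_k=0$. For $k\le m$ put $e_k=\dim V_k-(n-4r)(m-k)$. Then \eqref{rows} gives the bounds on $h^\pm$, and $\dim W$ gives the sums. Finally, $\deg D_k^*-1\le\dim V_k\le(\deg D_k+1)_+$, and
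\begin{align*}
\deg D_k-(n-4r)(m-k)&=w+2r-\kappa-2r(M-2m)&&(k\le m),\\
\deg D^*_k-(n-4r)(m-k)&=w+\kappa-2r(M-2m)&&(k<m).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{minus}
If $c$ is critical, then $h^-(S_c)\le(\chi-1)_+$.
\end{lemma}

\begin{proof}
Suppose not, and take the $e_k$ of Lemma \ref{levels}(b). Then $\sum(e_k)_+\ge\max\{\chi,1\}$, and $p=\max e_k$ satisfies $1\le p\le w-\kappa+1$.

If $n\ne20$, then $\kappa>1$, so $\chi\le(m+1)w$. But \eqref{chi} and \eqref{wrange} give
\[
\chi-(m+1)w\ge\frac{(n-2w)^2}{8n}-\frac12>0 .
\]

If $n=20$, then $w\ge\kappa>0.708$. Hence $p\le3w/2$ and all $e_k\ge-3$. The negative $e_k$ have sum at most $-2(m+1)$, so at most $(m+1)/3$ of the $e_k$ are positive. Thus $\chi\le w(m+1)/2$, which again contradicts \eqref{chi}.
\end{proof}

For the next two lemmas put
\[
\psi(s)=s\mu-\frac{s^2}{2n}-\frac n8+1 .
\]
Then $\psi'(s)\ge m$ for $s\le n/2$. By \eqref{chi} and \eqref{wrange}, $1-\chi\ge\psi(-w)$ and $-w<n/2$.

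\begin{lemma}\label{plus}
If $c$ is critical, then $h^+(S_c)\le\chi_++rm$.
\end{lemma}

\begin{proof}
Suppose not, and take the $e_k$ of Lemma \ref{levels}(a). The positive ones have sum at least $rm+1$. The negative ones have sum at most $-\max\{1,1-\chi\}$. Let $\nu$ be the number of negative $e_k$, so $1\le\nu\le m$, and let $-p$ be the least of them. Then $-w\ge\kappa+p-1$, and so
\[
p\nu\ge1-\chi\ge\psi(\kappa)+(p-1)m .
\]
As $\nu\le m$, this gives $\psi(\kappa)\le\nu\le m$. Each positive $e_k$ is at most $u=\fl{2r-2\kappa+1}$. Counting the $e_k$, we get
\begin{equation}\label{count}
\max\{1,\psi(\kappa)\}+\frac{rm+1}u\le m+1 .
\end{equation}
Each range of $n$ now gives a contradiction.
\begin{itemize}
\item If $n\ge36$, then $\psi(\kappa)>m$ by \eqref{room}.
\item If $21\le n\le35$, the table and $m\ge4$ give $\psi(\kappa)>m-1.4$ and $u\le2r-2$. So $(rm+1)/u\ge21/8$, and \eqref{count} fails.
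\item If $n=19$, then $u=r=2$, and \eqref{count} fails.
\item If $n=20$, then $u=3$. The left side of \eqref{count} minus the right side is at least $0.374m-1.83$, which is positive for $m\ge5$. For $m=4$ we have $w=\sqrt5(c+3)-90$, so $w\le-\kappa$ forces $w<-2.7$. Then all $e_k\le1$, and the positive ones cannot have sum $2m+1$ or more.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{prime}
If $c\equiv1\pmod4$ is critical and $\chi\ge1$, then $h^+(S'_c)\le\chi-1+rm$.
\end{lemma}

\begin{proof}
Here $\psi(-w)\le0$. Evaluating $\psi$, and using \eqref{room} for the last range, we find that $w>-\theta$ and
\begin{equation}\label{wlow}
\begin{gathered}
w>-0.34\quad(n\le20),\qquad w>-0.62\quad(n\le30),\\
w>-0.76\quad(n\le35),\qquad w>1-\kappa\quad(n\ge36).
\end{gathered}
\end{equation}
Take $M=2m$. Since $w>-\theta$, condition $\mathrm H(n)$ remains true when $d^*$ is lowered by $1/2$ or less.

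Let $u=(c-1)/4$. Then $S'_c$ is the space of sections of $u\Sigma+cF$ vanishing at $\Sigma\cap F$. The automorphisms of $\FF_4$ are transitive on $\Sigma$, so we may use any other point of $\Sigma$ instead. We use $\phi(P_0)$ if $i>0$, and keep $\Sigma\cap F$ if $i=0$. Let $W'\subset W$ be the subspace vanishing at this point.

The fiber through the point contains none of the $r$ nodes. The proof of Lemma \ref{columns}, with $c-1$ in place of $c$, gives $H^1(u\Sigma+(c-1)F-M\mathcal E)=0$. So $W$ restricts onto the sections on this fiber, and $\dim W'=\dim W-1$.

Apply the four steps in the proof of Lemma \ref{levels} to $W'$ along with $W$. We get integers $e'_k\le e_k$, with $e'_m\ge0$ and sum $\chi-1+rm$, such that $h^+(S'_c)\le\sum(e'_k)_+$. It is enough to show that $e'_k>-1$ for $k<m$.

If $w+\kappa>1$, then $e_k\ge1$ for $k<m$, and we are done. By \eqref{wlow} this covers $n\ge36$. In the other cases we show that the final space coming from $W'$ is bounded below with $d^*$ lowered by a small number $\epsilon$. This gives
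\begin{equation}\label{loss}
e'_k\ge w+\kappa-\epsilon\theta-1\qquad(k<m).
\end{equation}

Let $21\le n\le35$, so that $i>0$. Multiples of $f$ vanish at $\phi(P_0)$, so in step 1 only $V_0$ changes. It is replaced by its subspace of functions with pole order at most $u-1$ at $P_0$. The lower bound therefore holds with $D^*-\frac12P_0$ in place of $D^*$. Thus $\epsilon=1/a$ and $\epsilon\theta<0.55$. By \eqref{wlow} and the table, the right side of \eqref{loss} exceeds $-1$.

Finally let $n\in\{19,20\}$ and $w+\kappa\le1$. From $\chi\ge1$ we get $c\ge8m$ and $c\ge37$. The value $c=37$ occurs only for $(n,m)=(19,4)$, where $w>1$. So $j_0=\fl{c/8}\ge\max\{m,5\}$. The coefficient of $y^2$ in $f$ is a nonzero constant, so $f^{j_0}S_{c-8j_0}$ lies in $W$ but not in $W'$. Hence step 1 gives the same $V_j$ as before for $j<j_0$.

In step 2 we have $A=16$, $\gamma=17$ and $\deg D^*=2c-4\le16j_0+6$. For $k\ge j_0$ this gives $\deg D'^*_k\le0$, so no lower bound is required. For $k<j_0$ the proof of Lemma \ref{shear} applies with $\min\{J,j_0-1-k\}$ in place of $J$, and
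\[
j_0-1-k\ge\frac{\deg D^*-17(k+1)}{16}-\frac5{16}.
\]
The lower bound therefore holds with $D'^*-\frac5{16}P_0$ in place of $D'^*$. Thus $\epsilon=5/68$ and $\epsilon\theta<0.33$. Since $-0.34+0.708-0.33>0$, the right side of \eqref{loss} again exceeds $-1$.
\end{proof}

\begin{proposition}\label{small}
If $m\ge4$ and $19\le n\le24m+11$, every triangle has maximal rank for $m^n$.
\end{proposition}

\begin{proof}
Injectivity of restriction to the fat points passes to smaller triangles, and surjectivity passes to larger ones. So we need only consider critical $c$. For $S_c$, combine Lemmas \ref{collide}, \ref{minus} and \ref{plus}. If $\chi\le0$, this settles $S'_c$ as well. If $\chi\ge1$, then $h^-(S'_c)\le h^-(S_c)\le\chi-1$ by Lemma \ref{minus}. Lemmas \ref{collide} and \ref{prime} then give $h(S'_c;m^n)\le\chi-1$.
\end{proof}

\section{Additional Results}

The ideal $I(m;16)$ is rank minimal for all $m$ by \cite{HHF}. So in characteristic $0$ the two parts of the main theorem of \cite{HHF} that concern squares need neither their hypotheses on Hilbert functions nor their lower bounds on $m$.

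\begin{corollary}
If $n>9$ is a square, then $I(m;n)$ is rank minimal for every $m\ge1$.
\end{corollary}

It is asked in \cite{HHF} whether quasiuniform ideals are always rank minimal. We obtain the following case.

\begin{corollary}
Let $n\ge19$, $m\ge1$ and $s\ge0$, and let $\bm=(m^n,1^s)$. Then $I(\bm;n+s)$ is rank minimal.
\end{corollary}

\begin{proof}
A general simple point imposes one condition on any nonzero space of functions. So for $m\ge4$, Theorem \ref{tri} shows that every triangle has maximal rank for $\bm$, and Lemma \ref{conic} applies. For $m=1$ see \cite{GM}. For $m=2,3$ use \cite[Theorems 1.1 and 1.2]{BI}. These give the expected resolution for multiplicities at most $3$ when the length is at least $79$, and for multiplicities at most $2$ when there are more than five double points.
\end{proof}

\begin{remark}
The bound $19$ enters as follows. Lemma \ref{curves} needs $a\ge8$. For $a=8$ we have $i=0$, so step 2 in the proof of Lemma \ref{levels} is required, and it raises $A$ to $289/16>18$. The argument as given therefore does not apply to any $n\le18$. Characteristic $0$ is used in an essential way in the Wronskian argument of Lemma \ref{collide}.
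\end{remark}

\end{document}
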